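# The Secrecy Capacity Region of the Four-User Multi-Antenna Gaussian Broadcast Channel with Confidential Messages Is Not Computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A downlink transmitter often has to protect its users from one another. This paper studies the multi-antenna Gaussian broadcast channel with confidential messages (MGBC-CM), in which each message must be decoded by one user and hidden from all the others together. For two users the secrecy capacity region has an explicit formula. We show that for four users no algorithm can approximate the region to a prescribed accuracy. This holds for memoryless channels with rational channel matrices, independent white Gaussian noises and a total power constraint. First, a channel is built from an arbitrary graph, and a subspace coding scheme is shown to reach a target rate vector whenever the graph has a suitable projective packing. Next, a converse that is uniform in the blocklength extracts an approximate packing from any code operating near the target. The theorem MIP\* = RE then gives the result. In particular, every effectively evaluable family of outer bounds is loose for some four-user channel. Two examples illustrate the construction.

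## I. Introduction

Every user of a wireless downlink hears the signals meant for the other users. Information-theoretic secrecy asks how fast a transmitter can send while revealing essentially nothing to these unintended listeners. The subject began with the wiretap channel [1], [2], whose Gaussian versions are now solved for any number of antennas [3]–[5].

Liu and Poor [6] considered two single-antenna users, each of whom receives a confidential message and eavesdrops on the other. They determined the secrecy capacity region by matching secret dirty-paper coding with a computable Sato-type outer bound. Liu, Liu, Poor and Shamai [7] extended the result to two multi-antenna users. For any number of users, the region is known when there is no secrecy requirement [8] and when the only eavesdropper is external [9]. For more than two mutually confidential users, the usual model lets the unintended users cooperate. Achievable rates have been studied for this model [10], [11], but its capacity region has remained open.

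To see what can change beyond two users, suppose that each user signals in a subspace of the space-time input. Two users have only to share this space between them. With more users, reliability and secrecy can impose a whole system of orthogonality relations on the subspaces. The blocklength is unbounded, so the subspaces may have any dimension, and the projections onto them need not commute. Whether such a system has an approximate solution is undecidable, by the theorem MIP\* = RE of Ji, Natarajan, Vidick, Wright and Yuen [12].

Our goal is to turn this observation into a theorem about all codes. We prove that the secrecy capacity region of the four-user MGBC-CM is not computable. The main work is the converse. An arbitrary code need not be Gaussian or linear, so the projections have to be recovered from it, with errors that do not grow with the blocklength.

Uncomputability of capacity is known for channels with memory [15], [16], and exact solvability of network coding is undecidable [17]. Nonlocal games were embedded in multiple access channels in [18]. Marton's inner bound was recently shown to be suboptimal for discrete broadcast channels [19]. Our channel is classical, memoryless and Gaussian, and quantum strategies enter only as a source of hard matrix problems.

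The passage from games to graphs is due to Mančinska, Roberson and Varvitsiotis [13], and a gap-preserving version appears in [14]. Our converse uses the relation between mutual information and minimum mean-square error (MMSE) [20], which was applied to wiretap channels in [21]. It also uses a weak auxiliary observation, a device familiar from high-dimensional estimation [22].

Section II gives the model and the channel construction, and Section III states the results. Achievability is proved in Section IV and the converse in Section V. Section VI contains examples, and Section VII concludes.

## II. System Model and Definitions

### A. Channel Model

The transmitter sends a real vector $X$ in each channel use, and user $k$ receives
$$Y_k=H_kX+Z_k,\qquad k=1,\dots,K. \tag{1}$$
The noises are standard Gaussian vectors, independent across users and time. The matrices $H_k$ are known to everyone. A code of length $n$ must satisfy $\mathrm E|X^n|^2\le nP$. The channel is *rational* if $P$ and all entries of the $H_k$ are rational. Logarithms are natural.

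A stochastic encoder maps independent uniform messages $W_1,\dots,W_K$ to $X^n$. Let $Y_{-k}^n$ denote the outputs of all users other than $k$. A rate vector is *achievable* if it is the limit of the rates of codes, with $n\to\infty$, for which each user decodes its message with vanishing error probability and
$$\tfrac1n I(W_k;Y_{-k}^n)\to0,\qquad k=1,\dots,K. \tag{2}$$
The *secrecy capacity region* $\mathcal C$ is the set of achievable rate vectors. It is closed and convex, and it is closed under decreasing any rate toward zero.

### B. Graph Parameters

Let $\mathcal G$ be a graph on $\{1,\dots,\ell\}$, with $\ell\ge2$ and adjacency matrix $A$. Write $\tau_d=\frac1d\operatorname{tr}$ for $d\times d$ matrices. A *projective packing* of $\mathcal G$ is a family of orthogonal projections $P_1,\dots,P_\ell$ on some $\mathbb C^d$ such that $P_iP_j=0$ on every edge. Its *value* is $\sum_i\tau_d(P_i)$. We also use the relaxed quantity
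$$\varphi(\mathcal G)=\sup\Big\{\sum_i\tau_d(P_i)-2\sum_{\text{edges }\{i,j\}}\tau_d(P_iP_j)\Big\}, \tag{3}$$
where the supremum is over all $d$ and all Hermitian matrices $0\preceq P_i\preceq I$.

**Lemma 1.** There is an algorithm that maps a Turing machine to a graph $\mathcal G$ and an integer $0<q<\ell$ with the following properties. If the machine halts, then $\mathcal G$ has a projective packing of value $q$. Otherwise $\varphi(\mathcal G)\le q-1/(100\ell^4)$.

*Proof:* This is a consequence of [12], in the spirit of [13], [14]. See Appendix A. ∎

### C. The Channel of a Graph

Put $m=2\ell$ and identify $\mathbb R^m$ with $\mathbb C^\ell$. Define
$$\Omega=\operatorname{diag}(\omega_1,\dots,\omega_\ell),\quad \omega_j=\frac{j+\mathrm i}{j-\mathrm i},\qquad S=\frac A\ell,\qquad T=\begin{bmatrix}I\\S\end{bmatrix}.$$
We regard these as real rational matrices. Then $\Omega$ is orthogonal and $S$ is a symmetric contraction. The eigenvalues of the real matrix $\Omega$ are $\omega_{\pm1},\dots,\omega_{\pm\ell}$. They are at distance at least $\ell^{-2}$ from one another and from $1$. On blocks of channel uses, the three matrices act on each use separately.

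Fix rational numbers $\alpha,\gamma\in(0,1)$ such that $\delta=1-\gamma^2\le\frac14\min(\alpha,1-\alpha)$. Set
$$L=\frac{50}\delta,\quad \rho=\frac\delta L,\quad b=1+\rho^2,\quad \kappa=\frac{\delta^2}{100},\quad \Lambda=\frac{2L^2}\kappa,\quad \eta=\frac{\rho^2\delta^2}{64\Lambda},\quad P=\frac{18m}\eta.$$

The input is $X=(u_1,u_2,u_3,v_1,v_2,v_3)$, with each block in $\mathbb R^m$. Let
$$x_1=u_1+\gamma(\Omega u_2+u_3),\qquad x_2=u_2+\gamma(u_1+Su_3),\qquad x_3=Tu_3. \tag{4}$$
The four channel matrices are defined by
$$\begin{aligned}H_kX&=\big(x_k,\ \ Lu_k+\rho v_k,\ \ \delta u_{k-1}-v_{k-1}\big),\qquad k=1,2,3,\\ H_4X&=2(v_1,v_2,v_3),\end{aligned} \tag{5}$$
where the index $k-1$ is taken modulo 3. We call the three blocks of user $k\le3$ its *main* output, *probe* $k$, and *monitor* $k-1$.

Finally, put $\alpha_1=1-\alpha$ and $\alpha_2=\alpha_3=\alpha$. The target rate vector and its tolerance are
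$$R^*=\frac m2\Big(\alpha_1\delta,\ \alpha_2\delta,\ \alpha_3\delta,\ 3\log\frac4b\Big),\qquad \Delta=m(\delta^2,\delta^2,\delta^2,\eta). \tag{6}$$

## III. Main Result: Uncomputability of the Secrecy Capacity Region

**Theorem 1.** There is an algorithm that maps a Turing machine to a rational four-user MGBC-CM, a rational rate vector $R$, and a rational $\epsilon$ with $0<\epsilon\le\min_kR_k$, such that:

1. if the machine halts, then $R\in\mathcal C$;
2. if it does not halt, then $R-\epsilon(1,1,1,1)\notin\mathcal C$.

Theorem 1 rests on the following coding theorem, which does not depend on [12].

**Theorem 2.** There is an absolute constant $C$ such that the channel (5) has the following properties.

1. If $\mathcal G$ has a projective packing of value $\alpha\ell$, then $R^*-\Delta\in\mathcal C$.
2. If $R^*-2\Delta\in\mathcal C$, then $\varphi(\mathcal G)\ge\alpha\ell-C\ell^C\delta^{1/C}$.

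*Proof:* Part 1 is proved in Section IV, and part 2 in Section V. ∎

*Proof of Theorem 1:* Take $\mathcal G$ and $q$ from Lemma 1 and put $\alpha=q/\ell$. Choose a rational $\gamma$ so close to 1 that $\delta\le1/(4\ell)$ and $C\ell^C\delta^{1/C}<1/(100\ell^4)$. Choose a rational vector $R$ between $R^*-\frac32\Delta$ and $R^*-\Delta$, and put $\epsilon=m\eta/2$. Since $\eta\le\delta^2$, we have $R-\epsilon(1,1,1,1)\ge R^*-2\Delta\ge0$. Both claims now follow from Theorem 2. ∎

**Corollary 1.** No algorithm, given a rational four-user MGBC-CM, rational weights $\mu_k\ge0$ and a rational $\epsilon>0$, computes $\max_{R\in\mathcal C}\sum_k\mu_kR_k$ to within $\epsilon$. Hence no algorithm approximates $\mathcal C$ to a prescribed Hausdorff distance.

**Corollary 2.** Suppose that each rational four-user MGBC-CM is assigned a possibly infinite family of outer bounds. Suppose also that some procedure, given the channel and a rational rate vector, stops exactly when the vector violates one of these bounds. Then, for some channel, a vector outside $\mathcal C$ satisfies all the bounds.

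*Proof:* Both corollaries are proved in Appendix B. ∎

**Remark 1.** The two-user regions in [6], [7] are unions of explicit log-determinant or eigenvalue regions over compact parameter sets, so they can be evaluated to any accuracy. Corollary 1 excludes every such formula for four users. Corollary 2 applies to any effectively enumerable hierarchy of computable bounds, including multi-letter bounds of Sato type or auxiliary-receiver type [24].

**Remark 2.** The results extend to every $K\ge4$ by adding users with $H_k=0$. They hold for complex channels, since a complex channel with real matrices is equivalent to two uses of the real one. They also hold under strong secrecy: the converse needs only (2), and the scheme may use strongly secure wiretap codes [23].

## IV. Subspace Coding Scheme and Achievability Proof

Let $P_1,\dots,P_\ell$ be a projective packing on $\mathbb C^d$ of value $\alpha\ell$. Group the channel uses into blocks of $d$, and regard $\Pi=P_1\oplus\dots\oplus P_\ell$ as a real projection on $\mathbb R^{md}$. Then
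$$\Omega\Pi=\Pi\Omega,\qquad \Pi S\Pi=0,\qquad \operatorname{rank}\Pi=\alpha md. \tag{7}$$

The transmitter uses four independent wiretap encoders. It places $u_1$ in the range of $I-\Pi$, and places $u_2$ and $u_3$ in the range of $\Pi$. The vector $v=(v_1,v_2,v_3)$ carries $W_4$.

By (4) and (7), we have $(I-\Pi)x_1=u_1$ and $\Pi x_2=u_2$. Thus every user has an interference-free channel. For user 3, choose coordinates on the range of $\Pi$ that are orthonormal for the norm $|Tu_3|\ge|u_3|$. Then user $k\le3$ has $\alpha_kmd$ scalar channels of unit gain per block. User 4 has $3md$ scalar channels of power gain 4. Give each scalar channel power $p=3/\eta$, which meets the power constraint.

To check secrecy, give the users other than $k$ all codewords except that of user $k$. These codewords are independent of $W_k$, so this can only increase the leakage. For $k\le3$, the other users then observe $u_k$ only through their main outputs and monitor $k$. Their power gain is at most $\gamma^2+\delta^2$ in every direction. For $k=4$, they observe $v$ through the probes and monitors, with power gain $b$.

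The Gaussian wiretap theorem [3] therefore gives the rates
$$R_k=\frac{\alpha_km}2\log\frac{1+p}{1+(\gamma^2+\delta^2)p}\ge\alpha_km\Big(\frac{\delta-\delta^2}2-\frac1p\Big)\ge R_k^*-m\delta^2,\qquad k\le3,$$
$$R_4=\frac{3m}2\log\frac{1+4p}{1+bp}\ge R_4^*-m\eta.$$
This proves part 1 of Theorem 2.

## V. MMSE Outer Bound and Converse Proof

The four users play different roles. A rate near $R_4^*$ prevents each of the first three users from exploiting its own probe, although the probe remains useful for eavesdropping. Users 1 and 2 then force the code to select a projection that nearly commutes with $\Omega$. User 3 forces the remaining relation in (7).

Throughout, $N=mn$. For random vectors $f,g$ and a random matrix $M$, of any size, write
$$\langle f,g\rangle=\tfrac1N\mathrm E f^{\mathsf T}g,\quad \|f\|^2=\langle f,f\rangle,\quad \tau(M)=\tfrac1N\mathrm E\operatorname{tr}M,\quad \|M\|^2=\tau(M^{\mathsf T}M).$$

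### A. Reduction to Three Users

A *state* is a random tuple $\mathsf S=(W_1,W_2,W_3,U,u_1,u_2,u_3)$. Here the $W_k$ are finite-valued, $U$ is a random vector, and the $u_k\in\mathbb R^N$ have finite second moments. Define $x_k$ by (4).

The letters $G$ and $Z$ denote standard Gaussian vectors independent of the state. Let $G_1,G_2\in\mathbb R^N$ be independent, put $G_3=(G_1,G_2)$, and define
$$B_1=\gamma x_1+G_2,\qquad B_2=\gamma x_2+\Omega^{\mathsf T}G_1,\qquad B_3=\gamma x_3+G_3,$$
$$\mathcal E_k=\big(U,\ (W_j,u_j)_{j\ne k},\ B_k\big).$$
We regard $\mathcal E_k$ as the view of the eavesdroppers on $W_k$. Direct substitution in (4) shows that
$$\mathcal E_k\text{ determines }x_j+G_j\quad\text{for every }j\in\{1,2\}\setminus\{k\}. \tag{8}$$

**Lemma 2.** If $R^*-2\Delta\in\mathcal C$, then for some $n$ there is a state such that, for $k=1,2,3$,
$$H(W_k\mid U,x_k+Z)\le\frac{N\delta^2}2,\qquad r_k:=\frac{2}{N\delta}H(W_k\mid\mathcal E_k)\ge\alpha_k-5\delta. \tag{9}$$

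*Proof:* See Appendix C. ∎

### B. Two Estimation Lemmas

Let $G,G'$ be independent, and put $\tilde G=\gamma G+\sqrt\delta\,G'$. The first lemma gives two bounds on an equivocation. It then shows that, when both are nearly tight, the receiver's noise estimate is nearly orthogonal to everything the eavesdroppers know.

**Lemma 3.** Let $x,U,W$ be functions of the state, with $x$ square-integrable and $W$ finite-valued. Let $\mathcal E$ be a function of $(\mathsf S,G)$ that determines $(U,\gamma x+G)$. Assume that $H(W\mid U,x+\tilde G)\le N\delta^2/2$, and put
$$s=\mathrm E[\tilde G\mid U,W,x+\tilde G],\quad p=\|s\|^2,\quad p'=\|x-\mathrm E[x\mid\mathcal E]\|^2,\quad r=\frac{2H(W\mid\mathcal E)}{N\delta}.$$

1. We have $r\le p'+\delta$. If $x\in\mathbb R^N$, then also $r\le p+3\delta$.
2. Suppose that $x\in\mathbb R^N$ and $\max(p,p')\le r+\varepsilon$, where $\delta\le\varepsilon\le1$. Then $|\langle s,g\rangle|\le10\varepsilon^{1/4}$ for every $\mathcal E$-measurable $g$ with $\|g\|\le1$.

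The second lemma attaches a matrix to an estimator. Let $x$ and $V$ be functions of the state, with $x$ square-integrable, and let $\phi(y)=\mathrm E[x\mid V,x+Z=y]$. The *error map* of $(x,V)$, and its *matrix*, are
$$e(z)=\phi(x+z)-x,\qquad M=\mathrm E[e(Z)Z^{\mathsf T}\mid\mathsf S].$$
Both depend on the state. Note that $e(Z)=Z-\mathrm E[Z\mid V,x+Z]$. A bar denotes the mean given the state, so that $\bar e=\mathrm E[e(Z)\mid\mathsf S]$.

**Lemma 4.**

1. The matrix $M$ is positive semidefinite, and its range lies in any fixed subspace that contains $x$ almost surely. Moreover,
$$\tau(M)=\|e(Z)\|^2,\qquad \|e(Z)-MZ\|^2=\tau(M)-\tau(M^2). \tag{10}$$
2. Let $e_1,e_2$ be error maps on $\mathbb R^N$ with matrices $M_1,M_2$. If $\langle e_1(\tilde G),e_2(G)\rangle-\langle\bar e_1,\bar e_2\rangle\le\lambda^2$ for some $\lambda>0$, then $\tau(M_1M_2)\le2\lambda$.

*Proof:* Both lemmas are proved in Appendix C. ∎

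### C. Converse Proof of Theorem 2

Fix a state satisfying (9). We write $f\approx g$ if the norm, or absolute value, of $f-g$ is at most $C\ell^C\delta^{1/C}$. The absolute constant $C$ may increase from line to line, and nothing depends on $n$. We may assume that $\delta$ is below any fixed absolute constant, since otherwise the claim is trivial for large $C$.

For $k=1,2$, let $e_k$ and $M_k$ be the error map and matrix of $(x_k,(U,W_k))$. Put $s_k(z)=z-e_k(z)$. Then
$$p_k:=\|s_k(Z)\|^2=\langle s_k(Z),Z\rangle=1-\tau(M_k). \tag{11}$$
For $k=1,2,3$, put $p_k'=\|x_k-\mathrm E[x_k\mid\mathcal E_k]\|^2$.

*1) The bounds for users 1 and 2 are nearly tight.* Let $\{j,k\}=\{1,2\}$. By (8), the estimate $s_j(G_j)$ is $\mathcal E_k$-measurable. Since $\mathcal E_k$ contains $B_k$,
$$\gamma^2p_k'=\|G_j-\mathrm E[G_j\mid\mathcal E_k]\|^2\le\|G_j-s_j(G_j)\|^2=1-p_j.$$
On the other hand, (9) and Lemma 3 give
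$$\alpha_k-5\delta\le r_k\le\min(p_k+3\delta,\ p_k'+\delta).$$
Because $\alpha_1+\alpha_2=1$, these inequalities imply
$$p_k,\ p_k',\ r_k=\alpha_k+O(\delta),\qquad k=1,2. \tag{12}$$

*2) The two noise estimates are complementary.* By (12), part 2 of Lemma 3 applies to both users with $\varepsilon=O(\delta)$. For user 1, take $G=G_2$ and $g=s_2(G_2)$. For user 2, take $G=\Omega^{\mathsf T}G_1$ and $g=\Omega^{\mathsf T}s_1(G_1)$. The triple $(\mathsf S,G,\tilde G)$ has the same law in both cases, so
$$\langle s_1(\tilde G),s_2(G)\rangle\approx0,\qquad \langle s_2(\tilde G),\Omega^{\mathsf T}s_1(\Omega G)\rangle\approx0. \tag{13}$$
By (11),
$$\|G-s_1(\tilde G)-s_2(G)\|^2=1-(2\gamma-1)p_1-p_2+2\langle s_1(\tilde G),s_2(G)\rangle\approx0.$$
The same computation applies to the second relation in (13). Hence
$$G\approx s_1(\tilde G)+s_2(G),\qquad G\approx s_2(\tilde G)+\Omega^{\mathsf T}s_1(\Omega G). \tag{14}$$

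Take means given the state in (14) and subtract. This gives $(I-\Omega^{\mathsf T})\bar s_1\approx0$. The spectrum of $\Omega$ is at distance at least $\ell^{-2}$ from 1, so
$$\bar e_1=-\bar s_1\approx0. \tag{15}$$

*3) The code selects a projection.* By (11)–(13),
$$\langle e_1(\tilde G),e_2(G)\rangle=\gamma(1-p_1-p_2)+\langle s_1(\tilde G),s_2(G)\rangle\approx0.$$
Together with (15) and Lemma 4, this gives $\tau(M_1M_2)\approx0$. Put $D=I-M_1-M_2$. Expanding $\|D\|^2$ and using (10), we obtain
$$\|D\|^2+\sum_{k=1}^2\|e_k(Z)-M_kZ\|^2=p_1+p_2-1+2\tau(M_1M_2)\approx0. \tag{16}$$

Let $\Pi$ be the spectral projection of $M_1$ for the interval $(\frac12,\infty)$. Every $t\ge0$ satisfies $\operatorname{dist}(t,\{0,1\})^2\le t-t^2+2t(t-1)_+$. Also $\|M_1\|\le1$ by (10), and $M_1-I\preceq-D$ implies $\|(M_1-I)_+\|\le\|D\|$. Therefore, by (10) and (16),
$$\|M_1-\Pi\|^2\le\tau(M_1)-\tau(M_1^2)+2\|D\|\approx0.$$
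Since $\Pi$ is a function of the state, it is independent of $Z$. Thus (12) and (16) yield
$$s_1(Z)\approx(I-\Pi)Z,\qquad s_2(Z)\approx\Pi Z,\qquad \tau(\Pi)\approx\alpha. \tag{17}$$
Substitute (17) into the second relation of (14), and use $\tilde G\approx G$. This gives $\Omega^{\mathsf T}\Pi\Omega G\approx\Pi G$, that is,
$$\Omega\Pi\approx\Pi\Omega. \tag{18}$$

*4) User 3 enforces the edges.* Let $e_3$ and $M_3$ be the error map and matrix of $(\gamma x_3,(U,W_1,W_2,u_1,u_2))$. Then $e_3(G_3)=G_3-\mathrm E[G_3\mid\mathcal E_3]$. By (9) and Lemmas 3 and 4,
$$\alpha-O(\delta)\le\gamma^2p_3'=\tau(M_3)\le2. \tag{19}$$

Put $Q=\operatorname{diag}(\Pi,I-\Pi)$. By (8), the vector $(s_1(G_1),s_2(G_2))$ is $\mathcal E_3$-measurable, so it is orthogonal to $e_3(G_3)$. By (17), this vector is $\approx(I-Q)G_3$. Consequently,
$$\tau((I-Q)M_3)=\langle e_3(G_3),(I-Q)G_3\rangle\approx0. \tag{20}$$

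The range of $M_3$ lies in that of $T$. Hence $M_3=TFT^{\mathsf T}$, where $F\succeq0$ is the upper left block of $M_3$. Both diagonal blocks contribute nonnegative terms to (20), so $\tau((I-\Pi)F)\approx0$.

Let $\Pi_T$ be the orthogonal projection onto the range of $T\Pi$. It has the same rank as $\Pi$. Since $(I-\Pi_T)T=(I-\Pi_T)T(I-\Pi)$ and $T^{\mathsf T}T\preceq2I$,
$$\|(I-\Pi_T)M_3^{1/2}\|^2\le2\tau((I-\Pi)F)\approx0. \tag{21}$$
Using (20), (21), the Cauchy–Schwarz inequality and (10), we get
$$\tau(M_3)\approx\tau(Q\Pi_TM_3)\le\tfrac12\|Q\Pi_T\|^2+\tfrac12\tau(M_3^2)\le\tfrac12\|Q\Pi_T\|^2+\tfrac12\tau(M_3). \tag{22}$$

The matrix $(I-Q)\Pi_TT\Pi=(I-Q)T\Pi$ has upper block $0$ and lower block $\Pi S\Pi$. Therefore
$$\|Q\Pi_T\|^2=\tau(\Pi)-\|(I-Q)\Pi_T\|^2\le\tau(\Pi)-\tfrac12\|\Pi S\Pi\|^2.$$
Combining this with (17), (19) and (22) gives
$$\Pi S\Pi\approx0. \tag{23}$$

*5) Extracting the packing.* Complexify $\mathbb R^N$ and decompose it into the $2\ell$ eigenspaces of $\Omega$, each a copy of $\mathbb C^n$. Let $\Pi_0$ be the block-diagonal part of $\Pi$ in this decomposition. By the separation of the eigenvalues and (18),
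$$\|\Pi-\Pi_0\|\le\ell^2\|\Omega\Pi-\Pi\Omega\|\approx0.$$

Let $P_j$ be the block of $\Pi$ for the eigenvalue $\omega_j$. Then $0\preceq P_j\preceq I$, and $P_{-j}$ is the complex conjugate of $P_j$. By (17),
$$\mathrm E\sum_{j=1}^\ell\tau_n(P_j)=\ell\,\tau(\Pi)\approx\alpha\ell.$$
For an edge $\{i,j\}$, the $(i,j)$ block of $\Pi_0S\Pi_0$ is $P_iP_j/\ell$. By (23) we have $\Pi_0S\Pi_0\approx0$, and so $\mathrm E\,\tau_n(P_iP_j)\approx0$.

The expression in (3), evaluated at $P_1,\dots,P_\ell$, thus has expectation at least $\alpha\ell-C\ell^C\delta^{1/C}$. It is at most $\varphi(\mathcal G)$ for every realization. This proves part 2 of Theorem 2.

## VI. Examples

**Example 1.** Let $\mathcal G$ be a triangle, so that the transmitter has 36 antennas. The three coordinate projections of $\mathbb C^3$ form a packing of value 1. For $\alpha=1/3$, the scheme of Section IV is therefore time-sharing among three antenna assignments. Identity (24) in Appendix A shows that $\varphi(\mathcal G)=1$. Hence, for any $\alpha>1/3$ and all sufficiently small $\delta$, no code achieves $R^*-2\Delta$.

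**Example 2.** The magic square game [25] has three questions for each player and four admissible answers to each question. It has a perfect quantum strategy with $d=4$, and no perfect classical strategy. Its graph, built as in Appendix A, has 24 vertices and a packing of value 6. Thus $R^*-\Delta$ is achievable for $\alpha=1/4$, with 288 transmit antennas.

Here the projections cannot all commute. If they did, simultaneous diagonalization would give an independent set of size 6, and hence a perfect classical strategy. So no change of the time basis turns this scheme into time-sharing among antenna assignments.

## VII. Conclusion

We have shown that the secrecy capacity region of the MGBC-CM, which is explicit for two users, is not computable for four or more. Near a suitable rate vector, every code determines approximate solutions of prescribed orthogonality relations. Conversely, every exact solution gives a code built from Gaussian wiretap codes.

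In our construction, the number of antennas and the required accuracy depend on the Turing machine. The result therefore leaves room for coarse approximations and for exact solutions of special classes. It does not settle the case of three users, or the case in which every user has a single antenna.

## Appendix A: Nonlocal Games and the Proof of Lemma 1

We use the following form of MIP\* = RE [12, Sec. 12]. An algorithm maps each Turing machine to a two-player game with finite question and answer sets. If the machine halts, some finite-dimensional projective measurements on a maximally entangled state win with probability 1. Otherwise every finite-dimensional quantum strategy wins with probability at most $1/2$.

The perfect strategy in [12] is projective and consistent. Its projections therefore commute with the reduced state, and restricting to one eigenspace gives the maximally entangled form stated here. On that state, measurement operators $E$ and $F^{\mathsf T}$ have joint outcome probability $\tau_d(EF)$.

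Treat the two players' question sets as disjoint, and let $q$ be the total number of questions. We may assume that every question has at least two answers. The vertices of $\mathcal G$ are the pairs $(x,a)$ of a question and an answer. Join distinct answers to the same question. Also join $(x,a)$ to $(y,a')$ if the question pair $(x,y)$ has positive probability and the answers $(a,a')$ lose. Call the latter edges *losing*.

If the machine halts, take the first player's projections and the transposes of the second player's projections. They form a packing of value $q$.

Now put $g=1/(100\ell^4)$, and suppose that matrices $0\preceq P_{xa}\preceq I$ make the expression in (3) exceed $q-g$. Write $T_x=\sum_aP_{xa}$ and $\|E\|_d^2=\tau_d(E^*E)$. For each question,
$$\sum_a\tau_d(P_{xa})-\sum_{a\ne a'}\tau_d(P_{xa}P_{xa'})=1-\|I-T_x\|_d^2-\sum_a\tau_d(P_{xa}-P_{xa}^2). \tag{24}$$
Hence $\|I-T_x\|_d\le\sqrt g$ for every $x$, and the sum of $\tau_d(P_iP_j)$ over losing edges is at most $g/2$.

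Let $f(t)=\max(1,t)^{-1/2}$ and $E_{xa}=f(T_x)P_{xa}f(T_x)$. For each $x$, add $(I-T_x)_+$ to one of these matrices. The resulting matrices are positive semidefinite and sum to $I$. Since $|1-f(t)|\le|1-t|$, they satisfy $\|E_{xa}-P_{xa}\|_d\le3\sqrt g$.

Let the players use these measurements on a maximally entangled state, with transposes for the second player. There are at most $\ell^2/4$ losing edges, so the losing probability is at most
$$\sum_{\text{losing }\{i,j\}}\tau_d(E_iE_j)\le\frac g2+\frac{\ell^2}4\cdot6\sqrt g<\frac12.$$
Therefore the machine halts. ∎

## Appendix B: Proofs of Corollaries 1 and 2

Let $c(\mu)=\max_{R'\in\mathcal C}\mu\cdot R'$, and take $R$ and $\epsilon$ from Theorem 1. Consider the maximum of $\mu\cdot R-c(\mu)$ over probability vectors $\mu$. It is at most 0 if the machine halts. Otherwise it exceeds $\epsilon$, by the separating hyperplane theorem.

Each rate in $\mathcal C$ is at most $\frac P2\operatorname{tr}(H_k^{\mathsf T}H_k)$, so $c$ has a computable Lipschitz constant. Approximating $c$ on a sufficiently fine finite grid would therefore decide the halting problem. This proves Corollary 1.

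If the conclusion of Corollary 2 failed, its procedure would stop on $R-\epsilon(1,1,1,1)$ exactly when the machine does not halt. Running the procedure alongside the machine would decide the halting problem. ∎

## Appendix C: Section V Derivations

### Proof of Lemma 2

Associate with an observation $HX+Z$ the quadratic form $|HX|^2$. Forms add when observations with independent noises are combined. If $|H'X|^2\le|HX|^2$ for all $X$, then $H'$ is a contraction times $H$. In that case $H'X+Z'$ can be simulated from $HX+Z$, with the correct joint law with the input and the messages.

Take a sequence of codes achieving $R^*-2\Delta$. All vectors below are blocks of $n$ channel uses. By (2) and Fano's inequality,
$$H(W_k\mid Y_k)=o(n),\qquad H(W_k\mid Y_{-k},W_{-k})\ge n(R_k^*-2\Delta_k)-o(n). \tag{25}$$

*Step 1: the probe and monitor noises are unpredictable.* Let $Z_j'$ and $Z_j''$ be the noises of probe $j$ and monitor $j$. They belong to users $j$ and $j+1$ respectively, with indices modulo 3. Put
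$$\sigma_j'=\mathrm E[Z_j'\mid Y_j,W_j],\qquad \sigma_j''=\mathrm E[Z_j''\mid Y_{j+1},W_{j+1}].$$
Let $\mathcal A=(Y_{-4},W_{-4})$. Subtracting monitor $j$ from $\rho$ times probe $j$ gives $bv_j+\zeta_j$, where $\zeta_j=\rho Z_j'-Z_j''$. Hence, with $f_j=\|\mathrm E[\zeta_j\mid\mathcal A]\|^2$,
$$\|v_j-\mathrm E[v_j\mid\mathcal A]\|^2=(b-f_j)/b^2.$$
The noises of different users are independent, so $\langle\zeta_j,\sigma_j'\rangle=\rho\|\sigma_j'\|^2$ and $\langle\zeta_j,\sigma_j''\rangle=-\|\sigma_j''\|^2$. Both estimates are $\mathcal A$-measurable. The Cauchy–Schwarz inequality and $\rho\le1$ therefore give
$$f_j\ge\rho^2\max(\|\sigma_j'\|^2,\|\sigma_j''\|^2).$$

The probes and monitors together have the form $bL^2|u|^2+b|v|^2$. Thus $Y_4$ can be simulated from $Y_{-4}$ and an additional observation $J=\sqrt{4-b}\,v+Z$. By the Gaussian maximum-entropy bound and $b\le2$,
$$\begin{aligned}H(W_4\mid\mathcal A)-o(n)\le I(v;J\mid\mathcal A)&\le\frac N2\sum_j\log\Big(1+(4-b)\frac{b-f_j}{b^2}\Big)\\&\le nR_4^*-\frac N8\sum_jf_j.\end{aligned}$$
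Comparing with (25), we conclude that
$$\|\sigma_j'\|^2,\ \|\sigma_j''\|^2\le16\eta/\rho^2+o(1). \tag{26}$$

*Step 2: these outputs can be replaced by a weak public observation.* Let $U=\sqrt\kappa X+Z_U$, with fresh standard Gaussian noise. For $k\le3$, write $Y_k=(Y_k^{\rm m},Y_k^{\rm a})$, where $Y_k^{\rm m}$ is the main output. Let $\hat Y_k^{\rm a}$ be $Y_k^{\rm a}$ plus independent Gaussian noise of covariance $\Lambda I$.

The Fisher information of $Y_k^{\rm a}$ given $(Y_k^{\rm m},W_k)$ is $N(\|\sigma_k'\|^2+\|\sigma_{k-1}''\|^2)$, and it does not increase when noise is added. By de Bruijn's identity and (26),
$$h(\hat Y_k^{\rm a}\mid Y_k^{\rm m},W_k)-h(Y_k^{\rm a}\mid Y_k^{\rm m},W_k)\le\frac{16\Lambda\eta N}{\rho^2}+o(n)=\frac{N\delta^2}4+o(n).$$
The same difference without conditioning on $W_k$ is nonnegative. Hence replacing $Y_k^{\rm a}$ by $\hat Y_k^{\rm a}$ loses at most this much information about $W_k$.

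The form of $\hat Y_k^{\rm a}$ is at most $2L^2|X|^2/\Lambda=\kappa|X|^2$, so it can be simulated from $U$. Therefore
$$H(W_k\mid U,Y_k^{\rm m})\le N\delta^2/4+o(n). \tag{27}$$

*Step 3: definition of the state.* With fresh standard Gaussian noise $Z_0$, put
$$\tilde u=(u+\sqrt\kappa Z_0)/\sqrt{1-8\kappa}.$$
The state is $(W_1,W_2,W_3,U,\tilde u)$. Let $\tilde x_k$ and $\mathcal E_k$ be formed from it.

The map (4) satisfies $\sum_k|x_k|^2\le8|u|^2$. Thus $\sqrt{1-8\kappa}\,(\tilde x_k+Z)$ equals $x_k$ plus independent Gaussian noise of covariance at most $I$. It can be degraded to $Y_k^{\rm m}$, so (27) gives the first inequality in (9) for large $n$.

For the second inequality, put $T_1=T_2=I$ and $T_3=T$. Apart from the messages, $\mathcal E_k$ is equivalent to $(U,\tilde u_{-k},\gamma T_k\tilde u_k+Z)$. As an observation of $X$, it has form at most
$$\kappa|X|^2+\frac{|u_{-k}|^2}\kappa+\frac{\gamma^2|T_ku_k|^2}{1-8\kappa}. \tag{28}$$

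The outputs $Y_{-k}$ include the other two main outputs, the other two probes, monitor $k$, and $Y_4$. Apply the inequality $|y+w|^2\ge(1-\theta)|y|^2-(\theta^{-1}-1)|w|^2$, with $\theta=\kappa$ for the main outputs and $\theta=\frac12$ for the probes and the monitor. It shows that the form of $Y_{-k}$ is at least
$$(1-\kappa)\gamma^2|T_ku_k|^2+\frac{\delta^2}2|u_k|^2+\Big(\frac{L^2}2-\frac8\kappa\Big)|u_{-k}|^2+3|v|^2. \tag{29}$$
We have $|T_ku_k|^2\le2|u_k|^2$, $(1-8\kappa)^{-1}\le1+16\kappa$, $\delta^2/2=50\kappa$ and $L^2/2=12.5/\kappa$. Hence (29) dominates (28).

It follows that $\mathcal E_k$ can be simulated from $(Y_{-k},W_{-k})$. By (25), $r_k\ge\alpha_k-4\delta-o(1)$, which gives the second inequality in (9) for large $n$. ∎

### Proof of Lemma 3

We use the conditional form of the identity in [20]. Let $\xi$ be square-integrable, and let $z_\theta=\theta\xi+\beta_\theta$, where $\beta$ is a Brownian motion independent of $(\xi,\mathcal A)$. Then
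$$I(\xi;z_\Theta\mid\mathcal A)=\frac N2\int_0^\Theta\|\xi-\mathrm E[\xi\mid\mathcal A,z_\theta]\|^2\,d\theta. \tag{30}$$

Choose a Brownian motion $\beta$, independent of the state, with $\beta_{\gamma^2}=\gamma G$ and $\beta_1=\tilde G$. Put $y_t=tx+\beta_t$. For $\gamma^2\le t\le1$, let $\mathcal F_t$ consist of $U$ and the path of $y$ on $[\gamma^2,t]$. The pair $(U,y_t)$ is a sufficient statistic of $\mathcal F_t$ for the state, and $\mathcal E$ determines $\mathcal F_{\gamma^2}$. Define
$$a_t=\mathrm E[x\mid\mathcal F_t],\qquad a_t^W=\mathrm E[x\mid\mathcal F_t,W],$$
$$\psi(t)=\frac{2H(W\mid\mathcal F_t)}{N\delta},\qquad \psi_{\mathcal E}(t)=\frac{2H(W\mid\mathcal F_t,\mathcal E)}{N\delta}.$$
Then $\psi_{\mathcal E}\le\psi$, $\psi_{\mathcal E}(\gamma^2)=r$ and $\psi(1)\le\delta$.

*Part 1.* The increments of $\beta$ after time $\gamma^2$ are independent of $(\mathsf S,\mathcal E)$. Thus (30) gives
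$$\psi_{\mathcal E}(t)\ge r-\frac{t-\gamma^2}\delta\,p'. \tag{31}$$
Taking $t=1$ yields $r\le p'+\delta$.

Now let $x\in\mathbb R^N$. Then $\|x-a_t\|^2\le1/t\le1+2\delta$, and $\|x-a_t^W\|^2\ge\|x-a_1^W\|^2=1-p$. By (30), applied with and without $W$,
$$\psi(t)-\psi(1)=\frac1\delta\int_t^1\big(\|x-a_w\|^2-\|x-a_w^W\|^2\big)\,dw\le\frac{1-t}\delta(p+2\delta). \tag{32}$$
Taking $t=\gamma^2$ yields $r\le p+3\delta$.

*Part 2.* From (31), (32) and the hypothesis,
$$\frac2{N\delta}I(W;\mathcal E\mid\mathcal F_t)=\psi(t)-\psi_{\mathcal E}(t)\le4\varepsilon. \tag{33}$$

Let $\operatorname{av}_t$ denote the average over $[\gamma^2,1]$. Orthogonality of conditional expectations gives
$$\|y_t/t-a_t\|^2=1/t-\|x-a_t\|^2,\qquad \|a_t^W-a_1^W\|^2=\|x-a_t^W\|^2-(1-p).$$
By the equality in (32), the average of the sum of these two quantities is at most $2\delta+p-r+\delta\le4\varepsilon$. Moreover, $\|y_1-y_t/t\|^2\le2\delta$ and $s=y_1-a_1^W$. Therefore
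$$\operatorname{av}_t\|s+a_t^W-a_t\|^2\le18\varepsilon. \tag{34}$$

Next, observe $g$ weakly. Let $z_\theta=\theta g+\beta_\theta'$, where $\beta'$ is an independent Brownian motion and $0\le\theta\le\Theta=\delta\sqrt\varepsilon$. Let $a_{t,\theta}$ and $a_{t,\theta}^W$ be the estimates of $x$ obtained by conditioning on $z_\theta$ as well.

This observation changes the estimates only slightly. Given $x$ and $\mathcal F_{\gamma^2}$, the increment $y_1-y_{\gamma^2}$ is independent of $z_\theta$. Subtracting two instances of (30) therefore gives
$$\frac N2\int_{\gamma^2}^1\|a_{t,\theta}-a_t\|^2dt=I(z_\theta;y_1-y_{\gamma^2}\mid\mathcal F_{\gamma^2})\le I(z_\theta;g)\le\frac{N\theta}2.$$
The same argument holds conditionally on $W$. Thus, for every $\theta\le\Theta$,
$$\operatorname{av}_t\|a_{t,\theta}-a_t\|^2\le\sqrt\varepsilon,\qquad \operatorname{av}_t\|a_{t,\theta}^W-a_t^W\|^2\le\sqrt\varepsilon. \tag{35}$$

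Put $g_{t,\theta}=\mathrm E[g\mid\mathcal F_t,z_\theta,W]-\mathrm E[g\mid\mathcal F_t,z_\theta]$. Since $g$ is $\mathcal E$-measurable, (30) and (33) give
$$\frac N2\int_0^\Theta\|g_{t,\theta}\|^2d\theta=I(W;z_\Theta\mid\mathcal F_t)\le2N\delta\varepsilon.$$
Hence the average of $\|g_{t,\theta}\|^2$ over $\theta$ is at most $4\sqrt\varepsilon$.

The vector $a_{t,\theta}^W-a_{t,\theta}$ is a function of $(\mathcal F_t,z_\theta,W)$. It has mean zero given $(\mathcal F_t,z_\theta)$, and its norm is at most $\|x-a_t\|\le\sqrt2$. Consequently,
$$|\langle a_{t,\theta}^W-a_{t,\theta},g\rangle|=|\langle a_{t,\theta}^W-a_{t,\theta},g_{t,\theta}\rangle|\le\sqrt2\,\|g_{t,\theta}\|.$$
Averaging over $t$ and $\theta$, and using (34) and (35), we obtain
$$|\langle s,g\rangle|\le\sqrt{18\varepsilon}+2\varepsilon^{1/4}+2\sqrt2\,\varepsilon^{1/4}\le10\varepsilon^{1/4}.\qquad∎$$

### Proof of Lemma 4

*Part 1.* Differentiating Bayes' formula shows that $e$ is smooth and that
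$$\nabla e(z)=\operatorname{Cov}(x\mid V,\ x+Z=y)\big|_{y=x+z}\succeq0.$$
This Jacobian is integrable, since its expected trace is the MMSE. Gaussian integration by parts gives $M=\mathrm E[\nabla e(Z)\mid\mathsf S]$, which proves positivity and the statement about the range.

Since $e(Z)$ is the error in estimating $Z$, we have $\|e(Z)\|^2=\langle e(Z),Z\rangle=\tau(M)$. Also $\langle e(Z),MZ\rangle=\|MZ\|^2=\tau(M^2)$. This proves (10).

*Part 2.* For each value of the state, expand $e_k=\sum_{j\ge0}e_{k,j}$ into Hermite polynomials by degree. Then $e_{k,0}=\bar e_k$ and $e_{k,1}(z)=M_kz$. Define
$$c(t)=\sum_{j\ge0}t^j\langle e_{1,j}(Z),e_{2,j}(Z)\rangle.$$
By Mehler's formula, $c(\gamma)=\langle e_1(\tilde G),e_2(G)\rangle$. Also $c(0)=\langle\bar e_1,\bar e_2\rangle$.

For $0<t<1$, consider the smoothed map $e_k^t(z)=\mathrm E[e_k(\sqrt t\,z+\sqrt{1-t}\,Z')\mid\mathsf S]$, with $Z'$ a fresh standard Gaussian vector. Its Jacobian is positive semidefinite and square-integrable, and its expansion is $\sum_jt^{j/2}e_{k,j}$. Hence
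$$t\,c'(t)=\tau\big(\nabla e_1^t(Z)\,\nabla e_2^t(Z)\big)\ge0,$$
so $c$ is nondecreasing on $[0,1)$.

Since $\|e_k(Z)\|\le1$, the coefficients of $c$ have absolute sum at most 1. For $\lambda\le\gamma$, it follows that
$$\lambda\,\tau(M_1M_2)-\lambda^2\le c(\lambda)-c(0)\le c(\gamma)-c(0)\le\lambda^2.$$
For $\lambda>\gamma$, the claim follows from $\tau(M_1M_2)\le1$ and $\gamma\ge\frac12$. ∎
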